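\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Jac}{\operatorname{Jac}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
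\title[Cumulants of all orders in the planar Coulomb gas]{Linear statistics in the planar Coulomb gas:\\ cumulants of all orders for $0<\beta\le2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles with logarithmic repulsion in the plane, at inverse temperature $0<\beta\le2$, in a smooth potential with a regular simply connected droplet. For every smooth test function and every $q\ge1$, we prove that the $q$-th cumulant of the linear statistic is
$N^{2-q}E_q+(1-\beta/4)N^{1-q}S_q+O(N^{1-q-\delta})$.
The coefficients are derivatives of the energy and of the entropy of the equilibrium measure. No symmetry or analyticity is assumed, and the test function may move the edge of the droplet. Bourgade, Le Doussal and Schehr predicted the leading term for $q=3,4$, and proved it for $\beta=2$ and analytic data. Our proof combines localized $\db$ estimates in $N$ variables with a quasiconformal reduction of the edge to that of a rotationally invariant gas.
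\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview and related works}

Smooth linear statistics of the planar Coulomb gas have Gaussian fluctuations of order one. This was proved in the determinantal case $\beta=2$ in \cite{RV,AHM}, and for all $\beta>0$ in \cite{LS,BBNY}. The cumulants of order $q\ge3$ thus vanish in the limit. They are expected to do so at the rate $N^{2-q}$, with a coefficient obtained by differentiating the equilibrium energy in a tilted potential.

Wiegmann and Zabrodin \cite{WZ} computed this coefficient for $q=3,4$ and $\beta=2$. For radial data, it was computed at all orders in \cite{DLMS}. Bourgade, Le Doussal and Schehr \cite{BLS} derived boundary integrals for $q=3,4$, for general droplets, temperatures and dimensions. They proved these formulas in the plane for $\beta=2$ and data that are analytic near the droplet \cite[Proposition~4.1]{BLS}. In the determinantal analytic setting, Byun, Hedenmalm, Wennman and Yoo \cite{BHWY} have since expanded the free energy to all orders in $1/N$, for any connected droplet. Both works rest on asymptotics of planar orthogonal polynomials, which are not available for $\beta\neq2$. For general $\beta$, the free energy expansions of \cite{LS,BBNY} bound a remainder but not its derivatives. The missing estimate is stated in \cite[Remark~4.6]{BLS}.

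In this paper we prove that estimate for all $0<\beta\le2$, for derivatives of every order, and for $C^\infty$ data. We obtain the first two terms in the expansion of every cumulant.

The range $\beta\le2$ is the one in which H\"ormander's $L^2$ estimate \cite{Ho} applies to symmetric functions of the particles. This observation is not ours. Chafa\"i \cite{Ch} used it at $\beta=2$, and Rosenzweig \cite{Ro} and Boursier and Lebl\'e \cite{BL} used it for pair exponents at most $2$. These works prove Poincar\'e inequalities, and control the holomorphic projection by symmetry. Here we need a localized form of the estimate, and we must control the projection when there is no symmetry.

\subsection{Coulomb gas and linear statistics}

We use the normalization of \cite{BLS}:
\begin{equation}\label{law}
\dd\Pp_U=\frac1{Z_{N,U}}\prod_{i<j}|z_i-z_j|^\beta\,e^{-\beta N\sum_iU(z_i)}\prod_i\dd^2z_i,
\qquad \cL(f)=\sum_{i=1}^Nf(z_i).
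\end{equation}
For a measure $\mu$ we write $\widehat\mu(z)=\int\log|z-w|\,\dd\mu(w)$. Our assumptions are as follows.
\begin{enumerate}[(i)]
\item $U\in C^\infty(\C;\mathbb R)$, $f\in C_c^\infty(\C;\mathbb R)$, and $\liminf_{z\to\infty}U(z)/\log|z|>1$.
\item The droplet is the closure of a Jordan domain $D$ with $C^\infty$ boundary, and $a:=\Delta U>0$ on $\overline D$.
\item For the equilibrium measure $\mu=(2\pi)^{-1}a\one_D\,\dd^2z$, the function $U-\widehat\mu$, which is constant on $\overline D$, is strictly larger outside $\overline D$.
\end{enumerate}
These are the assumptions of \cite[Section~4.1]{BLS} without analyticity.

A \emph{regular family} consists of smooth Jordan domains $D_s$ and smooth functions $U_s$ on a fixed bounded neighborhood $\Omega$ of $\overline{D_0}$, depending smoothly on $s$ near $0$, such that:
\begin{itemize}
\item $\Delta U_s>0$, and $\mu_s=(2\pi)^{-1}\Delta U_s\one_{D_s}\dd^2z$ is a probability measure;
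\item $U_s-\widehat\mu_s$ is constant on $D_s$.
\end{itemize}
Let $\zeta_s$ be $U_s-\widehat\mu_s$ minus this constant. It is $C^1$, and $\Delta\zeta_s>0$ outside $D_s$. We may therefore shrink $\Omega$ so that $\zeta_s\ge c\dist(\cdot,D_s)^2$ on $\Omega$. We denote by $Z_N(s)$ and $\E_s$ the partition function and the expectation for $U_s$, with the particles confined to $\Omega$. The energy and the entropy are
\[
\cE(s)=\int U_s\,\dd\mu_s-\frac12\int\widehat\mu_s\,\dd\mu_s,\qquad
\cS(s)=\int\log\frac{\Delta U_s}{2\pi}\,\dd\mu_s ,
\]
and $\cE'(s)=\int\partial_sU_s\,\dd\mu_s$.

By Lemma~\ref{family} below, there is a regular family with $U_s=U+sf/\beta+O(s^{q+1})$. We use it to define
\begin{equation}\label{coeffs}
E_q=(-1)^{q-1}\beta\,\cE^{(q)}(0),\qquad S_q=(-1)^{q-1}\cS^{(q)}(0).
\end{equation}
For analytic data one can take $U_s=U+sf/\beta$ itself \cite[Lemma~4.2]{BLS}.

\subsection{Main results}

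Throughout, $\delta=10^{-3}$. We have not tried to optimize this value.

\begin{thm}\label{main}
Let $0<\beta\le2$ and assume (i)--(iii). For every $q\ge1$,
\begin{equation}\label{expansion}
\langle\cL(f)^q\rangle_c=N^{2-q}E_q+\Bigl(1-\frac\beta4\Bigr)N^{1-q}S_q+O_{\beta,U,f,q}\bigl(N^{1-q-\delta}\bigr).
\end{equation}
\end{thm}

The coefficients $E_2,E_3,E_4$ are given by the shape derivatives of \cite[Section~2]{BLS}, whose computation uses only the smoothness of the family. Let $f^D$ equal $f$ on $\overline D$ and be bounded and harmonic outside. Let $n$ be the outward normal, $M$ the curvature of $\partial D$, and $\Lambda^+$ the exterior Dirichlet-to-Neumann operator. With $J=\partial_nf-\Lambda^+f$, we have $E_2=(2\pi\beta)^{-1}\int_\C|\nabla f^D|^2$ and
\begin{align*}
E_3&=\frac1{2\pi\beta^2}\int_{\partial D}\frac{J^3}a\,\dd S,\\
E_4&=\frac1{2\pi\beta^3}\int_{\partial D}\left[\frac{4(\Delta f)J^3}{a^2}-\Bigl(\frac{2M}{a^2}+\frac{\partial_na}{a^3}\Bigr)J^4-3\frac{J^2}a\Lambda^+\Bigl(\frac{J^2}a\Bigr)\right]\dd S.
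\end{align*}
Hence Theorem~\ref{main} contains \cite[Proposition~4.1]{BLS}, and identifies the leading part of its error terms.

As a check, take $U=|z|^2/2$ and $f=|z|^2$. By scaling, the $q$-th cumulant equals
$(q-1)!\,(2/\beta N)^q\,[\beta N^2/4+(1-\beta/4)N]$.
This agrees with \eqref{expansion}, since $4\cE(s)$ and $\cS(s)$ both equal $\log(1+2s/\beta)$ up to constants.

Theorem~\ref{main} follows from an estimate on the remainder of the free energy.

\begin{thm}\label{remainder}
Let $0<\beta\le2$. For a regular family, set
\[
R_N(s)=\log Z_N(s)+\beta N^2\cE(s)+\Bigl(1-\frac\beta4\Bigr)N\cS(s).
\]
Then $R_N^{(q)}(0)=O(N^{1-\delta})$ for every $q\ge1$.
\end{thm}

\subsection{Main steps of the method}

The main step is Proposition~\ref{poly}. It says that on $|s|\le N^{-\varepsilon}$, the function $\partial_s\log Z_N$ is approximated to any power of $N$ by a polynomial of bounded degree. A bound on $R_N'$ then passes to all derivatives, with a loss of $N^{\varepsilon}$ for each.

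The approximation is proved separately in the bulk and at the edge. In the bulk, we show that the holomorphic projection of a local observable is constant. A derivative in $s$ then involves only nearby particles.

At the edge this argument fails, because correlations along the boundary are not expected to decay quickly. We parametrize the boundary by arclength for the metric $\Delta U_s|\dd z|^2$, and remove the resulting Beltrami coefficient from the bulk. This does not change the law of the particles near the edge. The new gas is a rotationally invariant one, tilted by a slowly varying function. Its only large dependence on $s$ is through a single rotationally invariant statistic, whose holomorphic projection is constant by symmetry.

Section~\ref{sec:apriori} contains a priori bounds, and Section~\ref{sec:bulk} treats the bulk. Proposition~\ref{poly} is proved in Section~\ref{sec:poly}, and the two theorems in Section~\ref{sec:end}.

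A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event has \emph{overwhelming probability} if its complement has negligible probability. The constants $C,c>0$ may change from line to line and do not depend on $N$.

\section{Equilibrium droplets and a priori bounds}\label{sec:apriori}

\subsection{Regular families}

\begin{lemma}\label{family}
Under (i)--(iii), for every $K\ge2$ there is a regular family with $D_0=D$ and $U_s=U+sf/\beta+O(s^K)$ on $\Omega$.
\end{lemma}

\begin{proof}
Put $\widetilde U_s=U+sf/\beta$. Given a smooth family $D_s$ with $D_0=D$, and constants $c_s$, set
\[
\sigma_s=(2\pi)^{-1}\Delta\widetilde U_s\one_{D_s}\dd^2z,\qquad m_s=\sigma_s(\C)-1,\qquad e_s=\widetilde U_s-\widehat\sigma_s-c_s\ \text{ on }\overline{D_s}.
\]
The function $e_s$ is harmonic in $D_s$ and jointly smooth up to the boundary. For $D_s=D$ and a suitable $c_s$, both $m_s$ and $e_s$ are $O(s)$.

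Suppose that $m_s=s^km+O(s^{k+1})$ and $e_s=s^ke+O(s^{k+1})$. A normal displacement $s^kv$ of the boundary adds $s^k(av/2\pi)\dd S$ to $\sigma_s$, at leading order. We choose $v$ so that
\[
\frac{av}{2\pi}\,\dd S=\frac1{2\pi}\Delta e^D-m\,\omega_\infty ,
\]
where $\omega_\infty$ is the harmonic measure of $\partial D$ seen from infinity. This measure has mass $-m$, and its potential in $D$ is $e$ plus a constant. After adjusting $c_s$, both errors are $O(s^{k+1})$.

When $k=K$, we extend $e_s$ to $\Omega$ as $s^K$ times a smooth function. We fix a smooth probability measure $\varrho$ with compact support in $D$, and take $U_s=\widetilde U_s-e_s-m_s\widehat\varrho$.
\end{proof}

\subsection{Bounds on the potential}

In the rest of this section and in Section~\ref{sec:bulk}, lengths are multiplied by $\sqrt N$, so that the particle density is of order one.

Fix a constant $C_*$. A \emph{gas} is a law on $\Omega^N$ with density proportional to $\prod_{i<j}|z_i-z_j|^\beta e^{-\beta\sum V(z_i)}$, satisfying the following conditions.
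\begin{itemize}
\item The open set $\Omega$ has diameter at most $C_*\sqrt N$, and contains the unit neighborhood of a smooth Jordan domain $D$.
\item $V\in C^{1,1}(\Omega)$ and $\Delta V\le C_*$. In $D$, the function $V$ is smooth with polynomially bounded derivatives, and $\Delta V\ge0$.
\item The measure $\mu=(2\pi)^{-1}\Delta V\one_D\dd^2z$ has mass $N$. The function $\zeta=V-\widehat\mu$ vanishes on $D$, and $\zeta\ge\dist(\cdot,D)^2/C_*$.
\end{itemize}
The gas is \emph{nondegenerate} if $\Delta V\ge1/C_*$ on $D$. After rescaling and adding a constant to the potential, the members of a regular family are nondegenerate gases. All the estimates below are uniform over gases.

We write $\pi_j$ for the conditional density of $z_j$ given the other particles, and
\[
u(z)=\sum_k\log|z-z_k|-\widehat\mu(z),\quad u_j(z)=u(z)-\log|z-z_j|,\quad d_Z(z)=\min_k|z-z_k|\wedge1 .
\]
The next proof uses the Lagrange polynomial argument of \cite{Am,AR}; see also \cite{Th}.

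\begin{lemma}\label{rigid}
We have $\pi_j\le Ce^{-\beta\zeta}$. For $C\log N\le t\le N$, the event $\cG_t$ that $\max_j\zeta(z_j)\le Ct$ and
\[
-Ct+\log d_Z\le u\le Ct\quad\text{on }\C
\]
has probability at least $1-e^{-t}$. The one-point intensity $\rho$ satisfies $\rho\ge N^{-C}$ on $D$.
\end{lemma}

\begin{proof}
The function $\log\pi_j+\beta C_*|z-z_0|^2/4$ is subharmonic. Hence $\pi_j(z_0)\le C\int_{B(z_0,1)}\pi_j\le C$ for $z_0\in\overline D$. Write $\pi_j=c_je^{\beta(u_j-\zeta)}$. Since $u_j$ is subharmonic outside $\overline D$ and tends to $-\infty$, we get $c_je^{\beta u_j}\le C$ on $\C$. This is the first claim.

We also have $\E[1/\pi_j(z_j)]=|\Omega|$. So, outside an event of probability $CN^2e^{-2t}$, the particles are $e^{-t}$-separated and $\pi_j(z_j)\ge e^{-2t}$ for all $j$. Then
\[
u_j(z_j)-\zeta(z_j)\ge\sup u_j-Ct ,
\]
which gives $\zeta(z_j)\le Ct$.

On the sphere, $u$ is subharmonic outside $\overline D$ and $u(\infty)=0$. Thus $u_*=\sup u$ is attained on $\overline D$, and $0\le u_*\le\sup u_j+C\log N$. By separation, $u_j$ varies by at most $1$ on $B(z_j,e^{-2t})$. Therefore
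\begin{equation}\label{small}
u(z)\ge u_*-Ct+\log|z-z_j|\quad\text{on }B(z_j,e^{-2t}).
\end{equation}
Outside these disks $u$ is superharmonic on the sphere, so $u\ge u_*-Ct$ there. Evaluating at infinity gives $u_*\le Ct$. This proves the second claim.

For the last claim, take $t=C\log N$ and $z\in D$. With probability at least $1/2$, the preceding bounds hold and $d_Z(z)\ge1/N$. Then $u_1(z)\ge-Ct$, $u_1(z_1)\le Ct$ and $\pi_1(z_1)\ge e^{-2t}$. Hence $\pi_1(z)\ge e^{-Ct}$.
\end{proof}

On $\cG_t$, the integral of $|u|$ over any unit disk is at most $Ct$. Hence, for $\varphi\in C_c^2(B(x,\varrho))$ and $\varrho\ge1$,
\begin{equation}\label{linear}
\Bigl|\cL(\varphi)-\int\varphi\,\dd\mu\Bigr|=\frac1{2\pi}\Bigl|\int u\Delta\varphi\Bigr|\le Ct\varrho^2\|\Delta\varphi\|_\infty .
\end{equation}
In particular, a disk of radius $\varrho$ contains at most $C(\varrho^2+t)$ particles. Also, every disk in $D$ of radius $C\sqrt t$ on which $\Delta V\ge1/C_*$ contains a particle.

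The bound on $\pi_j$ holds for the unconfined law \eqref{law} as well, with the same proof. By (i) and (iii), confining the particles to a fixed neighborhood of $\overline D$ changes that law by $O(e^{-cN})$ in total variation.

For a disk $B$, we denote by $\omega_B$ the configuration outside $B$. We also need a conditional bound. From now on, $\eta>0$ is fixed but arbitrarily small.

\begin{lemma}\label{condrigid}
Let $B=B(x,R)\subset D$ with $R\ge N^\eta$, and suppose $\Delta V\ge1/C_*$ on $B\setminus B(x,R/4)$. Suppose that $\Pp(\cG_R\mid\omega_B)\ge3/4$. Then, with conditional probability at least $1/2$, the particles in $B(x,R/2)$ are $N^{-C}$-separated and, for some number $u_*$,
\begin{equation}\label{twosided}
u_*-C\log N+\log d_Z\le u\le u_*\quad\text{on }B(x,R/4).
\end{equation}
\end{lemma}

\begin{proof}
Let $t=C\log N$, $B^-=B(x,R-1)$ and $u_*=\sup_{B^-}u$. We repeat the previous argument with the conditional densities $\pi_j/\int_B\pi_j$, which are bounded on $B^-$. With conditional probability at least $3/4$, each particle of $B^-$ is $e^{-t}$-separated from all others and satisfies \eqref{small}.

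Let $v=(u_*-Ct-u)_+$ outside the disks $B(z_j,e^{-2t})$, and $v=0$ on them. For $C$ large, $v$ is subharmonic in $B(x,R-2)$. On $\cG_R$ we have $v\le CR$, and every point with $R/3\le|z-x|\le R/2$ is within $\varrho_0=C\sqrt R$ of a particle $z_j$. Comparison with a harmonic function on the annulus $e^{-2t}<|z-z_j|<4\varrho_0$ gives
\[
\max_{|z-x|\le\varrho}v\le(1-c/t)\max_{|z-x|\le\varrho+5\varrho_0}v,\qquad R/3\le\varrho\le R/2 .
\]
After $c\sqrt R$ iterations we get $v\le1$ on $B(x,R/3)$. Together with \eqref{small}, this proves \eqref{twosided}.
\end{proof}

\section{Screening in the bulk}\label{sec:bulk}

\subsection{Holomorphic projections}

Let $A=B(x,\varrho)\subset\Omega$. Let $\cH_A$ be the space of symmetric functions in $L^2(\Pp)$ which, for almost every $\omega_A$, are holomorphic in the particles lying in $A$. We denote by $\Pi_A$ the orthogonal projection onto $\cH_A$. It acts separately for each $\omega_A$, commutes with functions of $\omega_A$, and preserves $\E[\,\cdot\mid\omega_A]$. If $A\subset B$, then $\cH_B\subset\cH_A$.

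The outside particles enter the conditional law only through $|\gamma|^2$, where
\[
\gamma=\prod_{z_i\in A}\prod_{z_k\notin A}\Bigl(1-\frac{z_i-x}{z_k-x}\Bigr)^{\beta/2}.
\]
Hence
\begin{equation}\label{gauge}
\Pi_A=\gamma^{-1}\Pi_A^0\gamma ,
\end{equation}
where $\Pi_A^0$ is the projection in the absence of outside particles.

Similarly, $\Pi_A$ and $\Pi_{A'}$ commute when $A$ and $A'$ are disjoint. Indeed, $\prod_{z_i\in A,z_k\in A'}(z_i-z_k)^{\beta/2}$ has a holomorphic branch. Conjugating by it makes the two projections act on different tensor factors.

We call $F$ \emph{local in $B(x,r)$} if it is a symmetric Lipschitz function that depends only on the particles in this disk, with $F$ and $\nabla F$ polynomially bounded. The next lemma is the only place where $\beta\le2$ is used. It is an exponentially weighted $\db$ estimate in the spirit of \cite{De}. The weight is attached to the index of the form.

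\begin{lemma}\label{agmon}
Let $A=B(x,\varrho)\subset B\subset\Omega$ be disks, and let $F$ be local in $B(x,r)$, with $1\le r\le\varrho/2$. Suppose that $V$ is smooth on $\overline B$, that $\Delta V\ge0$ on $B$, and that $\Delta V\ge1/C_*$ on $B(x,r)$ and on $A\setminus B(x,\varrho/2)$. Then, almost surely,
\[
\E\bigl[|\Pi_AF-\Pi_BF|^2\bigm|\omega_B\bigr]\le N^Ce^{-c\varrho}.
\]
\end{lemma}

\begin{proof}
Fix $\omega_B$ and let $n$ be the number of particles in $B$. Put $\varphi=\beta V-\beta\sum_{z_k\notin B}\log|\cdot-z_k|$. Multiplication by the Vandermonde determinant $\mathcal V$ identifies symmetric functions with the antisymmetric elements of $L^2(B^n,e^{-\Psi})$, where
\[
\Psi=\sum_i\varphi(z_i)+(2-\beta)\sum_{i<j}\log|z_i-z_j| .
\]
It also identifies the holomorphic subspaces, since an antisymmetric holomorphic function is divisible by $\mathcal V$.

We regularize $\Psi$. Let $\lambda_\epsilon$ be smooth and convex, constant near $-\infty$, equal to the identity on $[-1/\epsilon,\infty)$, and such that $\lambda_\epsilon''\le C\epsilon$. We obtain $\Psi_\epsilon\ge\Psi$ by replacing $\log$ with $\lambda_\epsilon\circ\log$ and adding $\sqrt\epsilon\sum|z_i|^2$.

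For $(0,1)$-forms in $L^2(e^{-\Psi_\epsilon})$, the Bochner--Kodaira identity reads
\begin{equation}\label{bochner}
Q(\alpha):=\|\db\alpha\|^2+\|\db^*\alpha\|^2=\sum_{i,j}\|\db_j\alpha_i\|^2+\int\Bigl(\sum_i\kappa(z_i)|\alpha_i|^2+\sum_{i<j}c_{ij}|\alpha_i-\alpha_j|^2\Bigr)e^{-\Psi_\epsilon}.
\end{equation}
Here $\kappa=\beta\Delta V/4+\sqrt\epsilon$ and, because $\beta\le2$, we have $0\le c_{ij}\le C\epsilon|z_i-z_j|^{-2}$.

For forms smooth on $\overline B{}^n$ with $\alpha_i=0$ on $\{z_i\in\partial B\}$, the identity follows by integration by parts, with no boundary term. Such forms are dense in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*$. Indeed, the unweighted $\db$-Neumann Laplacian of a polydisc has a complete system of eigenforms of this type \cite{Fu}, and a smooth weight gives an equivalent graph norm.

For a smooth real function $\theta$ on $\overline B$, write $\theta\alpha=(\theta(z_i)\alpha_i)_i$. Since $c_{ij}|z_i-z_j|^2\le C\epsilon$, expanding the right side of \eqref{bochner} gives, as $\epsilon\to0$ with $N$ fixed,
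\begin{align}
Q(e^\theta\alpha)&\le\Re Q(\alpha,e^{2\theta}\alpha)+\sum_i\int\bigl(|\db\theta(z_i)|^2+O(\epsilon)\bigr)|e^{\theta(z_i)}\alpha_i|^2e^{-\Psi_\epsilon},\label{ims1}\\
Q(\theta\alpha)&\le2\|\theta\|_\infty^2Q(\alpha)+\sum_i\int\bigl(2|\db\theta(z_i)|^2+O(\epsilon)\bigr)|\alpha_i|^2e^{-\Psi_\epsilon}.\label{ims2}
\end{align}

Let $g=\mathcal VF$, and let $P_\epsilon$ be the Bergman projection for $\Psi_\epsilon$. As $Q$ is coercive, we have $g-P_\epsilon g=\db^*\alpha$, where $\alpha$ solves $Q(\alpha,\cdot)=\langle\db g,\cdot\rangle$. Choose $\theta$ equal to $0$ on $B(x,\varrho/2)$ and to $c\varrho$ outside $B(x,3\varrho/4)$, with $|\db\theta|^2\le\kappa/4$. Where $\db_ig\ne0$, we have $\theta(z_i)=0$ and $\kappa(z_i)\ge c$. Thus \eqref{ims1} gives
\[
Q(e^\theta\alpha)\le2\Re\langle\db g,e^\theta\alpha\rangle\le C\|\db g\|\,Q(e^\theta\alpha)^{1/2}.
\]

Let $\chi\in C_c^\infty(A)$ equal $1$ on $B(x,3\varrho/4)$, with bounded gradient. Then $(1-\chi)\alpha=e^{-c\varrho}(1-\chi)e^\theta\alpha$. By \eqref{ims2}, $\|\db^*((1-\chi)\alpha)\|\le Ce^{-c\varrho}\|\db g\|$. If $H\in\cH_A$, integrating the $i$-th term by parts in $z_i$ gives $\langle\db^*(\chi\alpha),\mathcal VH\rangle=0$. Hence
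\[
|\langle g-P_\epsilon g,\mathcal VH\rangle|\le Ce^{-c\varrho}\|\db g\|\,\|\mathcal VH\| .
\]

Now let $\epsilon\to0$. Along a subsequence, $P_\epsilon g$ converges locally uniformly to a holomorphic $g_0$. The functions $(g-P_\epsilon g)e^{-\Psi_\epsilon/2}$ are bounded in $L^2$, so they converge weakly. For $h\in L^2(e^{-\Psi})$, the functions $he^{-\Psi_\epsilon/2}$ converge strongly. Taking $h$ holomorphic shows that $g_0=\mathcal V\,\Pi_BF$. The last inequality therefore passes to the limit, and it bounds $\Pi_A(F-\Pi_BF)=\Pi_AF-\Pi_BF$.
\end{proof}

\subsection{A Liouville argument}

A local projection is holomorphic in the inside particles by definition. By \eqref{gauge}, it is also holomorphic in the outside particles, up to infinity. We play these two properties against each other.

\begin{lemma}\label{liouville}
Let $F$ be local in $B(x,r)$, let $R\ge2r\ge N^\eta$, and put $B=B(x,R)$. Suppose that $B(x,4R^5)\subset D$, and that $\Delta V\ge1/C_*$ on $B(x,r)$ and on $B(x,4R^5)\setminus B(x,R/2)$. Then
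\[
\E\Var(\Pi_BF\mid\omega_B)\le N^Ce^{-cR}.
\]
\end{lemma}

\begin{proof}
Take $x=0$ and $d=R^5$. Put $G=\Pi_{B(0,3d)}F$ and $G'=\Pi_{B(0,d)}F$. By Lemma~\ref{agmon},
\[
\|G-G'\|_2^2\le N^Ce^{-cd},\qquad\|G-\Pi_BF\|_2^2\le N^Ce^{-cR}.
\]
Write a configuration as $(z,\omega)$, with $z\in B^n$ and $\omega=\omega_B$. Call $\omega$ good if $\Pp(\cG_R\mid\omega)>0$. The other $\omega$ have probability at most $e^{-R}$, and always $\Var(\Pi_BF\mid\omega)\le\|F\|^2_\infty$. It therefore suffices to bound the oscillation of $G(\cdot,\omega)$ on $B^n$ for good $\omega$. For these, $n\le CR^2$.

Choose intervals $I_1,\dots,I_n\subset[3d/2,2d]$ of length $N^{-2}$, at distance at least $N^{-2}$ from one another and from the moduli of the points of $\omega$. Let $\mathbb S=\{z\in\C^n:|z_i|\in I_i\text{ for all }i\}$.

On each torus $\{|z_i|=\varrho_i\}\subset\mathbb S$, the function $G(\cdot,\omega)$ has only nonnegative frequencies in each variable. By \eqref{gauge}, $G'(\cdot,\omega)$ has only nonpositive ones. So every nonconstant Taylor coefficient of $G$ is a Fourier coefficient of $G-G'$. Parseval's identity, Cauchy--Schwarz and integration over the radii give
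\begin{equation}\label{torus}
\sup_{z\in B^n}|G(z,\omega)-G(0,\omega)|^2\le N^{Cn}\int_{\mathbb S}|G-G'|^2\,\dd^{2n}z .
\end{equation}

For fixed $\omega$, the Gibbs density $\varpi(z,\omega)$ is proportional to $\prod_{i<j}|z_i-z_j|^\beta\prod_ie^{\beta v(z_i)}$. Here $v=u-\sum_i\log|\cdot-z_i^0|$, computed in any configuration $(z^0,\omega)\in\cG_R$. On the annuli $\{|z|\in I_i\}$ we have $v\ge-CR^2\log N$. On $|z|=2R$ we have $v\le CR$. Since $v+C_*|z|^2/4$ is subharmonic, $v\le CR^2$ on $B$. Consequently,
\[
\int_{B^n}\varpi(z,\omega)\,\dd^{2n}z\le e^{CR^4\log N}\inf_{\mathbb S}\varpi(\cdot,\omega).
\]
We multiply this by \eqref{torus}, integrate over good $\omega$, and sum over $n\le CR^2$ and over the at most $N^n$ choices of labels. The mean squared oscillation of $G$ is then at most $e^{CR^4\log N}\|G-G'\|_2^2\le e^{-cd}$.
\end{proof}

\subsection{Independence of the boundary condition}

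Lemma~\ref{liouville} leaves open the possibility that $\Pi_BF$ depends on $\omega_B$. To exclude it, we remove the background from an annulus around the observable. This leaves the conditional mean of $F$ almost unchanged, and it makes the two sides of the annulus cheap to decouple.

\begin{proposition}\label{screen}
Consider a nondegenerate gas. Let $r\ge N^\eta$ and $B(x,r^{201})\subset D$. Let $F$ be local in $B(x,r)$, and put $A=B(x,2r)$. Then $\|\Pi_AF-\E F\|_2$ is negligible. In particular,
\begin{equation}\label{decor}
\Cov(F,H):=\E FH-\E F\,\E H\ \text{ is negligible}
\end{equation}
whenever $H$ is polynomially bounded and $H$ or $\overline H$ belongs to $\cH_A$.
\end{proposition}

\begin{proof}
We may assume that $F$ is real and $x=0$. We write $B(\varrho)=B(0,\varrho)$, $R=r^{40}$, $B=B(R)$ and $\omega=\omega_B$.

\smallskip\noindent\emph{Step 1: the deformation.}
Let $\theta$ be a smooth cutoff equal to $1$ on $\{4r\le|z|\le r^5\}$ and supported in $\{3r\le|z|\le2r^5\}$. Let $\chi$ equal $1$ on $B(r^{10})$ and be supported in $B(2r^{10})$, with the natural derivative bounds. Set
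\[
g=-\chi\,\widehat{\theta\mu},\qquad V_\tau=V+\tau g,\qquad0\le\tau\le1 .
\]
Then $|g|\le Cr^{10}\log N$. Moreover, $\Delta g=-\theta\Delta V$ up to a term $O(r^{-10}\log N)$ supported in $|z|\ge r^{10}$. Thus $V_\tau$ defines a gas $\Pp_\tau$, with the same droplet and with background $\mu_\tau$. We have $\Delta V_\tau\ge c$ in $D$ outside the support of $\theta$, and $\mu_1$ vanishes on $\{4r\le|z|\le r^5\}$.

On the event $\cG_r$ of any of these gases, $|\cL(g)|\le Cr^{30}\log N$. Applying this under $\Pp_\tau$ to bound the normalization, and then under $\Pp_0$, we get
\begin{equation}\label{transfer}
\E_0Y\le e^{r^{31}}\E_\tau Y+e^{-r}\|Y\|_\infty\qquad(Y\ge0).
\end{equation}

\smallskip\noindent\emph{Step 2: the conditional mean is unchanged.}
Put $\mathsf m_\tau(\omega)=\E_\tau[F\mid\omega]$ and $e_\tau(\omega)^2=\Var_\tau(\Pi_AF\mid\omega)$, with projections taken under $\Pp_\tau$. By Lemma~\ref{agmon}, $e_\tau^2\le N^Ce^{-cr}+2\Var_\tau(\Pi_BF\mid\omega)$. Lemma~\ref{liouville} and \eqref{transfer} then give
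\[
\E_0e_\tau^2\le N^Ce^{-cr}.
\]
Since $g$ is harmonic in $B(3r)$, the statistic $\cL(g)$ is the real part of a polynomially bounded $H\in\cH_A$. As $F-\Pi_AF$ is conditionally orthogonal to $H$,
\[
|\partial_\tau\mathsf m_\tau|=\beta|\Cov_\tau(F,\cL(g)\mid\omega)|\le N^Ce_\tau .
\]
Hence $\mathsf m_1-\mathsf m_0$ is negligible in $L^2(\Pp_0)$. Using \eqref{transfer} once more, we see that with overwhelming $\Pp_0$-probability,
\begin{equation}\label{typical}
e_1(\omega)\le e^{-cr},\qquad\Pp_1(\cG_R\mid\omega)\ge3/4 .
\end{equation}
It remains to find a constant $c_F$ such that $\mathsf m_1(\omega)-c_F$ is negligible under \eqref{typical}.

\smallskip\noindent\emph{Step 3: a reference event.}
Let $V^{\rm in}$ be the potential of the restriction of $\mu_1$ to $B(4r)$, and let $n_0=\lfloor\mu_1(B(4r))\rfloor$. Let $c_F$ be the mean of $F$ for $n_0$ particles confined to $B(5r)$ in the potential $V^{\rm in}$.

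Fix $K$. Let $\mathcal B$ be the event that $B(5r)$ contains $n_0$ particles and that
\begin{equation}\label{outer}
\sum_{|z_j|\ge5r}\log|z-z_j|-V_1(z)+V^{\rm in}(z)
\end{equation}
oscillates by at most $N^{-K}$ on $B(5r)$. On $\mathcal B$, we have $\E_1[F\mid\omega_{B(5r)}]=c_F+O(N^{C-K})$. This conditional expectation is also that of $\Pi_AF$, so it is within $e_1(\omega)$ of $\mathsf m_1(\omega)$ in $L^2(\Pp_1(\cdot\mid\omega))$. It is therefore enough to prove
\begin{equation}\label{cheap}
\Pp_1(\mathcal B\mid\omega)\ge\exp(-C_K\log^3N).
\end{equation}

\smallskip\noindent\emph{Step 4: proof of \eqref{cheap}.}
Consider a configuration satisfying the conclusion of Lemma~\ref{condrigid}. Testing \eqref{twosided} against radial cutoffs, as in \eqref{linear}, gives three facts:
\begin{itemize}
\item $\mathcal A=\{5r\le|z|\le r^5/2\}$ contains $O(\log N)$ particles;
\item $B(5r)$ contains $n_0+O(\log N)$ particles;
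\item $\mathcal R=\{3r^5\le|z|\le4r^5\}$ contains at least $cr^{10}$ particles.
\end{itemize}
Fix an integer $m=O_K(1)$ with $r^m\ge N^{K+1}$. We remove a set $\mathcal J$ of $O(\log N)$ particles: all those in $\mathcal A$, any excess over $n_0$ in $B(5r)$, and enough particles of $\mathcal R$ for what follows. We put them back in three groups. The first fills any deficit in $B(5r)$, and the second goes to $\mathcal R$. These particles may be placed anywhere at distance at least $1/N$ from all others. The third group has $m$ particles.

Before the third group is placed, \eqref{outer} is harmonic in $B(r^5/2)$. Write it as a constant plus $\Re h$, with $h$ holomorphic and $h(0)=0$. It differs from the original $u$ by the potential of a charge of total variation $O(r^2)$. So its mean oscillation on $B(r^5/2)$ is $O(r^2\log N)$, and $|h|\le Cr^{-1}\log N$ on $B(2r^2)$.

Let $T$ be the Taylor polynomial of $e^{-h}$ of degree $m-1$, and put $p(z)=T(z)-(z/r^2)^m$. The zeros of $p$ are within $o(r^2)$ of the points $r^2e^{2\pi ik/m}$. On $B(5r)$ we have $pe^h=1+O(r^{-m})$. If we place the third group within $N^{-K-1}$ of these zeros, the new configuration belongs to $\mathcal B$.

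To compare probabilities, fix $\mathcal J$, its three groups, and the positions of all other particles. As a function of the positions $(y_i)_{i\in\mathcal J}$, the density is proportional to $\prod_{i<j}|y_i-y_j|^\beta\prod_ie^{\beta v(y_i)}$. Here $v=u-\sum_{j\in\mathcal J}\log|\cdot-z_j|$, computed in any one of the original configurations.

By \eqref{twosided}, $v\ge u_*-C\log^2N$ at the new positions. Also $v\le u_*+C\log^2N$ on $B(4r^5)$. Near the removed points, this upper bound follows from their separation and the subharmonicity of $v+C_*|z-z_j|^2/4$. The new positions are $1/N$-separated and fill a set of volume at least $N^{-C|\mathcal J|}$. So the new configurations have at least $\exp(-C\log^3N)$ times the mass of the original ones. There are at most $N^{C\log N}$ choices of $\mathcal J$ and of its groups, and \eqref{cheap} follows.

\smallskip
We have shown that $\|\Pi_AF-c_F\|_2$ is negligible under $\Pp_0$. Since $\E\Pi_AF=\E F$, we may replace $c_F$ by $\E F$. Applying the result to $F$ and $\overline F$ gives \eqref{decor}.
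\end{proof}

\subsection{The electric field}

We need \eqref{decor} for two observables that are not local:
\[
T_1(x)=\sum_j\frac1{x-z_j},\qquad T_2(x)=\sum_{i\ne j}\frac1{(x-z_i)(x-z_j)} .
\]

\begin{lemma}\label{field}
Consider a nondegenerate gas. Let $r\ge N^\eta$ and $B(x,(20r)^{201})\subset D$. If $H$ is a polynomially bounded function of $\omega_{B(x,20r)}$, then $\Cov(H,T_1(x))$ and $\Cov(H,T_2(x))$ are negligible.
\end{lemma}

\begin{proof}
Take $x=0$ and $\E H=0$. We write $[G]=\E HG$, and use $\approx$ for equality up to a negligible error. Let $r\le\varrho\le10r$, let $F$ be local in $B(\varrho)$, and let $G$ be a polynomially bounded function of $\omega_{B(2\varrho)}$. By \eqref{decor},
\begin{equation}\label{factor}
[FG]\approx\E F\cdot[G],\qquad[F]\approx0 .
\end{equation}
This extends to the singular kernels used below. Indeed, the joint density of two particles is bounded by Lemma~\ref{rigid}, so truncating a kernel at distance $N^{-K}$ costs $O(N^{C-K})$ in $L^1$.

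Let $\chi$ equal $1$ on $B(2r)$ and be supported in $B(3r)$. For $|z|,|z'|\le5$, put
\[
\varphi(z)=\sum_j\frac{1-\chi(z_j)}{z-z_j},\qquad h_1(z)=[\varphi(z)],\qquad h_2(z,z')=[\varphi(z)\varphi(z')].
\]
These functions are holomorphic. Replacing $\chi$ by a cutoff at radius $6r$ changes $\varphi$ by a local function. Hence
\begin{equation}\label{onefield}
[F\varphi(z)]\approx\E F\cdot h_1(z)\quad\text{for $F$ local in $B(3r)$}.
\end{equation}

For $\psi\in C_c^\infty(B(4))$ and a bounded function $G$ of $\omega_{B(4)}$, integration by parts gives $[G\mathcal W]=0$, where
\[
\mathcal W=\cL(\partial\psi-\beta\psi\,\partial V)+\frac\beta2\sum_{i\ne j}\frac{\psi(z_i)\chi(z_j)}{z_i-z_j}+\frac\beta2\sum_i\psi(z_i)\varphi(z_i).
\]
The first two terms are local in $B(3r)$. By Cauchy's formula on $|z|=5$, the third is an integral of products of $\varphi(z)$ with functions local in $B(r)$.

With $G=1$, \eqref{factor} gives $\int\psi\rho h_1\approx0$. We take $\psi$ to be $\overline{h_1}$ times a nonnegative cutoff. Since $\rho\ge N^{-C}$, we obtain $h_1\approx0$ on $B(3)$.

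Next take $G=\varphi(z')$ with $|z'|<3$. The local terms are negligible by \eqref{onefield}, so $\int\psi\rho\,h_2(\cdot,z')\approx0$. As before, $h_2\approx0$ on $B(3)^2$.

Finally, there are $F_1,F_2$ local in $B(3r)$ such that
\[
T_1(0)=F_1+\varphi(0),\qquad T_2(0)=F_2+2F_1\varphi(0)+\varphi(0)^2+\varphi'(0).
\]
Each term has negligible bracket.
\end{proof}

\section{Polynomial approximation of the tilted mean}\label{sec:poly}

We return to macroscopic units, fix a regular family, and put $L=\sqrt N$. The preceding results are applied after rescaling.

\begin{proposition}\label{poly}
For all $\varepsilon>0$ and $K$, there are an integer $k$ and polynomials $p_N$ of degree at most $k$ such that
\[
\sup_{|s|\le N^{-\varepsilon}}|\partial_s\log Z_N(s)-p_N(s)|=O(N^{-K}).
\]
\end{proposition}

We have $\partial_s\log Z_N=-\beta N\,\E_s\cL(\partial_sU_s)$. We will split the expectation into $O(N)$ terms. For each term we construct functions $\varphi_0,\dots,\varphi_k$ of $s$ such that $\varphi_0$ equals the term up to a negligible error, and
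\begin{equation}\label{chain}
\varphi_j'=\varphi_{j+1}+O(N^{-K-2})\quad(j<k),\qquad\varphi_k=O(N).
\end{equation}
Integrating $k$ times proves the proposition, provided that $k\varepsilon\ge K+3$.

The construction uses a scale $\ell=N^\eta$. A quantity is \emph{moderate} if it is $O(\ell^C)$, with $C$ depending only on $k$ and $K$. We choose $\eta$ last, so small that the moderate quantities below are $O(N^{1/4})$.

\subsection{Coordinates near the edge}

We parametrize $\partial D_s$ by the unit circle, proportionally to arclength for the metric $\Delta U_s|\dd z|^2$. By Borel's lemma, the parametrization has an extension whose $\db$ derivative vanishes to infinite order on the circle. We extend it further to a diffeomorphism $\Theta_s$ from a fixed neighborhood of $\overline\D$ onto a neighborhood of $\overline{D_s}$. All of this can be done smoothly in $s$. The pulled-back density
\[
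b_s=(\Delta U_s\circ\Theta_s)\Jac\Theta_s
\]
is then \emph{constant on the unit circle}. We denote this constant by $\bar b_s$, and put $\lambda(s)=\bar b_s-\bar b_0$.

Let $w=\Theta_s^{-1}(z)$ and $y=|w|-1$. With a smooth partition of unity in $w$, independent of $s$, we split $\partial_sU_s$ into three kinds of terms:
\begin{itemize}
\item $O(N)$ bulk terms, each supported in a disk of radius $1/L$ within $\{y\le-\ell/5L\}$;
\item one edge term, supported in $\{|y|\le\ell/2L\}$;
\item an outer term, vanishing on $\{y\le\ell/5L\}$.
\end{itemize}
The outer term is negligible by Lemma~\ref{rigid}.

\subsection{The bulk terms}

Consider a bulk term whose disk has center $w_0$. We translate the gas so that $\Theta_s(w_0)$ is at the origin, and call $U_s^\flat$ the translated potential. Up to an error $O(e^{-cN})$, we may keep the confining domain fixed. Let $r=\ell^{1/300}$.

Consider real polynomials $F_s$ in statistics $\cL(h_s)$, where $h_s$ is supported in $B(0,4^jr/L)$. We require that $h_s$ be smooth with polynomially bounded derivatives, and that all its $s$-derivatives be moderate. The bulk term is of this form with $j=0$. By \eqref{linear}, $\E_sF_s$ is moderate. Moreover,
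\[
\partial_s\E_sF_s=\E_s\partial_sF_s-\beta\Cov_s\bigl(F_s,\cL(N\partial_sU_s^\flat)\bigr).
\]

Write $N\partial_sU_s^\flat$ as its affine Taylor polynomial at $0$ plus a remainder $v_s=O(N|z|^2)$. Let $\chi$ equal $1$ on $A=B(0,2\cdot4^jr/L)$ and be supported in $B(0,4^{j+1}r/L)$. The statistics of the affine part and of $(1-\chi)v_s$ are real parts of elements of $\cH_A$. By \eqref{decor}, up to a negligible error,
\[
\partial_s\E_sF_s=\E_s\partial_sF_s-\beta\,\E_s[F_s\cL(\chi v_s)]+\beta\,\E_sF_s\,\E_s\cL(\chi v_s).
\]
Every observable on the right is of the same form, with $j+1$ in place of $j$. Iterating $k$ times gives \eqref{chain}.

\subsection{Reduction of the edge to a radial gas}

Put $W=\ell^5$ and $\Omega^*=\{|w|<1+2W/L\}$. Let $\vartheta=\vartheta_0(Ly/\ell)$, where $\vartheta_0$ is a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Choose a smooth positive radial function $b^*$, equal to $\bar b_0$ near the unit circle, such that $\mu^*=(2\pi)^{-1}b^*\one_\D\dd^2w$ has mass one. Let $U^*$ be the radial function with $\Delta U^*=b^*$ and $U^*=\widehat{\mu^*}$ on $\D$. Put $\zeta^*=U^*-\widehat{\mu^*}$.

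For small $\lambda$, the potential $U^*+\lambda\vartheta y^2/2$ on $\Omega^*$ defines a rotationally invariant nondegenerate gas $\Pp^*_\lambda$ with droplet $\D$. Thus
\[
\dd\Pp_\lambda^*\propto e^{\lambda X}\dd\Pp_0^*,\qquad X=-\beta N\cL(\vartheta y^2/2).
\]

Let $(e_p)_{p\in\mathbb Z^2}$ be the real Fourier basis of a large square containing $\overline\D$, and set
\[
\xi_p=(1+|p|)^{-2}\Bigl(\cL(e_p)-N\int e_p\,\dd\mu^*\Bigr).
\]
Let $\cG$ be the event that $|\xi_p|<\ell$ for all $p$, and that every disk of radius $\ell/L$ contains at most $C\ell^2$ particles.

\begin{lemma}\label{weld}
For $|s|\le N^{-\varepsilon}$, there is a law $\dd\nu_s\propto e^{Q_s}\dd\Pp^*_{\lambda(s)}$ with the following properties.
\begin{enumerate}[(a)]
\item Let $H$ be a polynomially bounded function of the points $w_j$ lying in $\{|y|\le\ell/2L\}$. Then $\E_sH-\E_{\nu_s}H$ is negligible.
\item We have
\[
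Q_s=\sum_pc_p(s)\xi_p+\sum_{p,p'}c_{pp'}(s)\xi_p\xi_{p'}+\cL(v_s).
\]
Each $s$-derivative of the coefficients is absolutely summable, uniformly in $N$. The function $v_s$ is supported in $\{|y|\le2\ell/L\}$, and it is $O(\ell^3/L)$ together with each $s$-derivative.
\item The event $\cG$ has overwhelming probability under $\nu_s$ and under $\Pp^*_{\lambda(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_s$ be a smooth extension across the circle of $(\zeta_s\circ\Theta_s-\zeta^*)|_{y\ge0}$. Since $\Theta_s$ is conformal to infinite order on the circle,
\[
g_s=\lambda(s)y^2/2+O(y^3),\qquad\Delta g_s=b_s-b^*+O(y^\infty).
\]
Put $b_s^1=b^*+\Delta(\vartheta g_s)$. Then $b_s^1=b^*+o(1)$, its integral over $\D$ is $2\pi$, and $b_s^1-b_s$ is negligible on $\{-\ell/L\le y\le0\}$. For $0\le\tau\le1$, let
\[
\mu^\tau=(2\pi)^{-1}\bigl((1-\tau)b_s+\tau b_s^1\bigr)\one_\D\,\dd^2w .
\]

Let $\kappa_s$ be the Beltrami coefficient of $\Theta_s^{-1}$ on $D_s$, extended by zero. It is smooth, and vanishes to infinite order on $\partial D_s$. Let $\phi_\tau=z+O(1/z)$ be the homeomorphic solution of $\db\phi_\tau=\tau\kappa_s\partial\phi_\tau$. It is a diffeomorphism of $\C$, jointly smooth in $(s,\tau,z)$ \cite{AB,AIM}. Put $\Phi_\tau=\phi_\tau\circ\Theta_s$. Then $\Phi_0=\Theta_s$, and $\Phi_1$ is holomorphic in $\D$.

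On $\Phi_\tau(\Omega^*)$, consider the potential
\[
U^\tau=\widehat{(\Phi_\tau)_*\mu^\tau}+\bigl((\zeta^*+\vartheta g_s)\one_{y>0}\bigr)\circ\Phi_\tau^{-1}.
\]
It defines a nondegenerate gas with droplet $\Phi_\tau(\D)$, uniformly in $s$ and $\tau$. At $\tau=0$, it agrees with $U_s$ up to a constant on $\{y\le\ell/L\}$. By Lemma~\ref{rigid}, the two laws are at negligible distance in total variation.

We pull these laws back to $\Omega^*$ by $\Phi_\tau$, and differentiate in $\tau$. Let $z_i=\Phi_\tau(w_i)$, $\psi=\partial_\tau\phi_\tau\circ\phi_\tau^{-1}$, and $\mathsf k(z,z')=(\psi(z)-\psi(z'))/(z-z')$. Up to a constant, the logarithmic derivative of the density is
\begin{equation}\label{generator}
\Re\Bigl(\frac\beta2\sum_{i\ne j}\mathsf k(z_i,z_j)+2\cL(\partial\psi)-\beta N\sum_i\int\mathsf k(z_i,\cdot)\,\dd(\Phi_\tau)_*\mu^\tau\Bigr)-\beta N\cL(\widehat\sigma),
\end{equation}
where $\sigma=(\Phi_\tau)_*(\mu^1-\mu^0)$ has mass zero. Since $\psi$ vanishes at infinity,
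\[
\psi(z)=\frac1\pi\int\frac{\db\psi(x)}{z-x}\,\dd^2x,\qquad
\mathsf k(z,z')=-\frac1\pi\int\frac{\db\psi(x)}{(z-x)(z'-x)}\,\dd^2x .
\]
So the first part of \eqref{generator} equals $\Re\int(a_1T_1+a_2T_2)\,\dd^2x$, with $a_1,a_2$ polynomially bounded. The functions $a_1,a_2$ and the density of $\sigma$ vanish outside the droplet. They are negligible on the image of $\{y\ge-\ell/L\}$.

For $x$ in the image of $\{y\le-\ell/L\}$, Lemma~\ref{field} applies with $r=\ell^{1/300}$. Thus $H$ has negligible covariance with $T_1(x)$ and $T_2(x)$. In particular, the function $x\mapsto\Cov(H,\sum_j\log|x-z_j|)$ has negligible gradient on this connected set. As $\sigma$ has mass zero, $\Cov(H,\cL(\widehat\sigma))$ is negligible too. Hence the expectations of $H$ at $\tau=0$ and at $\tau=1$ differ by a negligible amount.

It remains to write out the law at $\tau=1$. The derivative $\db\Phi_1$ is negligible on $\Omega^*$. So, with a uniformly negligible error on $\Omega^*\times\Omega^*$,
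\[
\log\Bigl|\frac{\Phi_1(w)-\Phi_1(w')}{w-w'}\Bigr|=\mathsf K_s(w,w'):=\log\Bigl|\int_0^1\partial\Phi_1(w'+t(w-w'))\,\dd t\Bigr| .
\]
The kernel $\mathsf K_s$ is smooth near $\overline\D\times\overline\D$. The potential of $\mu^1-\mu^*$ is $\vartheta g_s\one_\D$. Writing $\mathsf f=\sum_j\delta_{w_j}-N\mu^1$, we find that the law at $\tau=1$ is proportional to $e^{Q_s}\dd\Pp^*_{\lambda(s)}$, up to a factor negligibly close to one. Here, modulo constants,
\[
Q_s=\frac\beta2\iint\mathsf K_s\,\dd\mathsf f\,\dd\mathsf f+\int\Bigl(\log\Jac\Phi_1(w)-\frac\beta2\mathsf K_s(w,w)\Bigr)\dd\mathsf f(w)+\cL(v_s),
\]
and $v_s=-\beta N\vartheta\,(g_s-\lambda(s)y^2/2)$. This proves (a).

For (b), we cut off the smooth functions in $Q_s$ away from $\overline\D$ and expand them in the basis $(e_p)$. We also use
\[
N\int e_p\,\dd(\mu^1-\mu^*)=\frac N{2\pi}\int_\D\vartheta g_s\Delta e_p=O(|p|^2\ell^3/L),
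\]
and the same bound for $s$-derivatives. Part (c) follows from \eqref{linear} with $t=c\ell$, applied to $\Pp^*_{\lambda(s)}$ and to the gas $\tau=1$.
\end{proof}

\subsection{The edge term}

The function $\partial_sQ_s$ is moderate on $\cG$, whereas $X$ is a sum of $L$ local terms of moderate size. We show that differentiating in the direction $X$ nevertheless costs only a moderate factor. The argument resembles quasi-adiabatic continuation for gapped quantum systems \cite{HW}.

Let $\mathcal X$ be a set of $\lceil L\rceil$ equally spaced points on the unit circle. For $x\in\mathcal X$, let $A_x=B(x,W/L)$, and let $\Pi_x$ be the projection $\Pi_{A_x}$ for $\Pp^*_{\lambda(s)}$. With an angular partition of unity, we write $X=\sum_xX_x$, where $X_x$ is a linear statistic supported in $B(x,3\ell/L)$.

The function $\Pi_{\Omega^*}X$ is holomorphic on $(\Omega^*)^N$ and invariant under simultaneous rotations. It is therefore equal to the constant $\bar X=\E^*_{\lambda(s)}X$. By Lemma~\ref{agmon},
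\begin{equation}\label{defect}
\mathsf D:=\bar X-\sum_x\Pi_xX_x\quad\text{satisfies}\quad\|\mathsf D\|_{L^2(\Pp^*_{\lambda(s)})}\le N^Ce^{-cW}.
\end{equation}

We call the following operators \emph{letters}:
\begin{enumerate}[(1)]
\item the projections $\Pi_x$;
\item multiplication by $\cL(h_s)$, where $h_s$ vanishes outside some $A_x$, and $h_s$ and each of its $s$-derivatives are $O(1)$;
\item multiplication by $\xi_p$.
\end{enumerate}
A \emph{word} is a product of letters, whose length is bounded in terms of $k$ and $K$. A \emph{polynomial of size $\sigma$} is a linear combination of words whose coefficients, and each of their $s$-derivatives, have absolute sum $O(\sigma)$. We apply such an operator $O$ to the constant function $1$, and set
\[
\langle O\rangle_s=\E_{\nu_s}[\one_\cG\,O1].
\]

\begin{lemma}\label{words}
For a word $O$, the quantity $\langle O\rangle_s$ is moderate. There are polynomials $O',O''$ of moderate size such that
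\[
\partial_s\langle O\rangle_s=\langle O'\rangle_s-\langle O\rangle_s\langle O''\rangle_s+O(N^{-K-3}).
\]
\end{lemma}

\begin{proof}
\emph{Norms.} Let $S$ be a union of boundedly many disks $A_x$, including all those that occur in $O$. Call two configurations equivalent if they agree outside $S$ and have the same number of particles in each component of $S$. The letters of $O$ act separately on each class. Let $\Gamma_S\supset\cG$ be the union of the classes that meet $\cG$.

On such a class, $S$ contains $O(W^2)$ particles. Each $\xi_p$ varies by $O(W^3/L)$, and $Q_s$ varies by at most $1$. So the conditional laws under $\nu_s$ and $\Pp^*_{\lambda(s)}$ are comparable, and each letter has moderate norm. Hence
\begin{equation}\label{opnorm}
\|\one_{\Gamma_S}OG\|_{L^2(\nu_s)}\le C\ell^C\|\one_{\Gamma_S}G\|_{L^2(\nu_s)}
\end{equation}
for every $G$. This proves the first claim. By Lemma~\ref{weld}(c) and Cauchy--Schwarz, it also lets us replace $\cG$ by $\Gamma_S$ in $\langle O\rangle_s$, at negligible cost.

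On $\Gamma_S$ we have $|Q_s|\le C\ell^4$. Since $\Pp^*_{\lambda(s)}(\cG)\ge1/2$, it follows that $\dd\nu_s/\dd\Pp^*_{\lambda(s)}\le e^{C\ell^4}$ there. As $W=\ell^5$, the bounds \eqref{defect} and \eqref{opnorm} show that
\begin{equation}\label{defect2}
\E_{\nu_s}[\one_\cG\,O\mathsf D]\ \text{ is negligible}.
\end{equation}

\smallskip\noindent\emph{The derivative.} Put $\mathsf Y=\partial_sQ_s+\lambda'(s)(X-\bar X)$. Then
\[
\partial_s\langle O\rangle_s=\langle\partial_sO\rangle_s+\langle\mathsf YO\rangle_s-\langle O\rangle_s\,\E_{\nu_s}\mathsf Y,
\]
and $\E_{\nu_s}\mathsf Y=\langle\mathsf Y\rangle_s$ up to a negligible error. By Lemma~\ref{weld}(b), $\partial_sQ_s$ is a polynomial of moderate size. Differentiating the orthogonality relations that define $\Pi_x$ gives
\[
\partial_s\Pi_x=\lambda'(s)\,\Pi_x\,\cL(-\beta N\vartheta y^2\one_{A_x}/2)\,(1-\Pi_x).
\]
So $\partial_sO$ is also a polynomial of moderate size.

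It remains to treat $\langle(X-\bar X)O\rangle_s$, including the case of the empty word. By the definition of $\mathsf D$,
\begin{equation}\label{key}
(X-\bar X)O1=\sum_x[\Pi_xX_x,O]1+\sum_x(1-\Pi_x)X_xO1-O\mathsf D .
\end{equation}
The last term is handled by \eqref{defect2}.

\smallskip\noindent\emph{The commutators.} For a function $G$, let $G^x$ be its value after the particles in $A_x$ are moved to $x$. Put $\delta_xG=G-G^x$. Then $G^x$ is a function of $\omega_{A_x}$, and $\delta_x\xi_p$ is $W/L$ times a letter of type (2).

We expand $[\Pi_xX_x,O]$ by the Leibniz rule. A letter of type (1) or (2) attached to $A_{x'}$ commutes with $\Pi_xX_x$ unless $A_x$ meets $A_{x'}$. This happens for only $O(W)$ points $x$. For a letter of type (3), we have $[\Pi_xX_x,\xi_p]=[\Pi_x,\delta_x\xi_p]X_x$. This has size $O(\ell^C/L)$ for each of the $\lceil L\rceil$ points $x$. So the first sum in \eqref{key} is a polynomial of moderate size applied to $1$.

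\smallskip\noindent\emph{The second sum.} Fix $x$. Let $G=(1-\Pi_x)X_xO1$, and take $S\supset A_x$. The function $\one_{\Gamma_S}\exp(Q_s^x)$ depends only on $\omega_{A_x}$. It is therefore orthogonal to $G$ in $L^2(\Pp^*_{\lambda(s)})$, and
\[
\E_{\nu_s}[\one_{\Gamma_S}G]=\E_{\nu_s}\bigl[\one_{\Gamma_S}\bigl(1-e^{-\delta_xQ_s}\bigr)G\bigr].
\]
By Lemma~\ref{weld}(b), $\delta_xQ_s$ is a polynomial of size $O(\ell^C/L)$, and it is $O(N^{-1/4})$ on $\Gamma_S$. We replace $1-e^{-\delta_xQ_s}$ by its Taylor polynomial of degree $4(K+4)$. By \eqref{opnorm}, the error is $O(N^{-K-4})$. What remains is a polynomial of size $O(\ell^C/L)$. Summing over $x$ gives a polynomial of moderate size.
\end{proof}

By Lemma~\ref{weld}, the edge term equals $\langle O\rangle_s$ up to a negligible error, where $O$ is a polynomial of size $L$ in letters of type (2). Applying Lemma~\ref{words} $k$ times gives \eqref{chain}. This completes the proof of Proposition~\ref{poly}.

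\section{Derivatives of the tilted mean}\label{sec:end}

\subsection{Mean expansion}

We now bound the first derivative of $R_N$. We use the transport form of the loop equation from \cite{LS}, and estimate the anisotropy term by Proposition~\ref{screen}.

\begin{lemma}\label{mean}
Uniformly for $s$ near $0$, we have $R_N'(s)=O(N^{1-2\delta})$.
\end{lemma}

\begin{proof}
Choose a smooth vector field $\psi$, compactly supported in $\Omega$, such that $\partial_s\mu_s+\dv(\psi\mu_s)=0$. It is obtained by solving a Neumann problem in $D_s$ and extending the solution. Then $\cS'(s)=-\int\dv\psi\,\dd\mu_s$. Put
\[
\mathsf k(z,z')=\frac{\psi(z)-\psi(z')}{z-z'},\qquad\mathsf f=\sum_j\delta_{z_j}-N\mu_s,\qquad\mathsf A=\iint_{z\ne z'}\mathsf k\,\dd\mathsf f\,\dd\mathsf f .
\]
Integration by parts gives
\[
\E_s\Bigl[\cL(\dv\psi)+\frac\beta2\Re\sum_{i\ne j}\mathsf k(z_i,z_j)-\beta N\cL(\psi\cdot\nabla U_s)\Bigr]=0 .
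\]
Using $\Re\int\mathsf k(z,\cdot)\,\dd\mu_s=(\partial_s+\psi\cdot\nabla)\widehat\mu_s(z)$ and $\cE'=\int\partial_sU_s\,\dd\mu_s$, we rewrite this as
\begin{equation}\label{ward}
\partial_s\log Z_N+\beta N^2\cE'=\E_s\Bigl[\cL(\dv\psi)+\frac\beta2\Re\mathsf A-\beta N\cL\bigl((\partial_s+\psi\cdot\nabla)\zeta_s\bigr)\Bigr].
\end{equation}

We work on $\cG_t$ with $t=\log^2N$. By \eqref{linear}, the first term on the right is $-N\cS'+O(t)$. The function $(\partial_s+\psi\cdot\nabla)\zeta_s$ vanishes in $D_s$ and is $O(\dist(\cdot,D_s)^2)$ outside. So the last term is $O(Lt^C)$. It suffices to prove that
\begin{equation}\label{aniso}
\E_s\mathsf A=-N\int\partial\psi\,\dd\mu_s+O(N^{1-2\delta}),
\end{equation}
because $\Re\partial\psi=\frac12\dv\psi$.

Write $\mathsf k=\mathsf k_1+\mathsf k_2\,e(z-z')$, where $e(z)=\bar z/z$. Here $\mathsf k_1$ and $\mathsf k_2$ are the averages of $\partial\psi$ and $\db\psi$ over the segment $[z,z']$, so both are smooth. The part of $\mathsf A$ coming from $\mathsf k_1$ is
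\[
\iint\mathsf k_1\,\dd\mathsf f\,\dd\mathsf f-\cL(\partial\psi)=-N\int\partial\psi\,\dd\mu_s+O(t^2).
\]

Let $r=N^{1/500}$. We split the other part with a cutoff $\theta=\vartheta_0(L|z-z'|/r)$. The kernel $\mathsf k_2e(1-\theta)$ is smooth, and applying $\Delta_z\Delta_{z'}$ to it gives $O((|z-z'|+r/L)^{-4})$. Since $2\pi\mathsf f=\Delta u$, it contributes $O(t^2N/r^2)$.

Now consider the kernel $\mathsf k_2e\theta$. Its integral against $N\mu_s$ in one variable is $O(r^2)$. It is $O(r^3/L)$ at distance more than $2r/L$ from $\partial D_s$, since $e$ has zero angular mean. So the terms involving $\mu_s$ contribute $O(Lr^4)$. Let $\chi$ be a radial bump of mass one supported in the unit disk. The remaining sum over pairs equals
\[
N\int\db\psi(x)F_x\,\dd^2x+O(Lr^3),\qquad F_x=\sum_{i\ne j}\chi(L(z_i-x))\,e(z_i-z_j)\,\theta(z_i,z_j).
\]
We have $F_x=O(r^4)$. The points $x$ within $(3r)^{201}/L$ of $\partial D_s$ thus contribute $O(Lr^{205})$. For the other points outside $D_s$, we have $F_x=0$.

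Let $x$ be one of the other points of $D_s$. After a radial truncation of $e$ at distance $N^{-K}$, the function $F_x$ is local in $B(x,3r/L)$. Rotating the particles about $x$ by an angle $\alpha$ multiplies it by $e^{-2i\alpha}$. We integrate by parts along a smooth vector field $v$ that equals $i(z-x)$ on $A=B(x,6r/L)$ and is supported in $B(x,7r/L)$. This gives $2i\,\E_sF_x=\Cov_s(F_x,\mathcal W)$, where
\[
\mathcal W=\cL(\dv v)+\beta\Re\sum_{i<j}\frac{v(z_i)-v(z_j)}{z_i-z_j}-\beta N\cL(v\cdot\nabla U_s).
\]
On $A$, the function $v\cdot\nabla U_s$ is a harmonic polynomial plus $O(|z-x|^3)$. So $\mathcal W$ is the real part of a polynomially bounded element of $\cH_A$, plus an error $O(r^3/L)$ for each particle in $A$. By \eqref{decor}, $\E_sF_x=O(r^9/L)$.

The total error in \eqref{aniso} is $O(t^2N/r^2+Lr^{205})=O(N^{1-2\delta})$.
\end{proof}

\subsection{Proof of the main results}

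\begin{proof}[Proof of Theorem~\ref{remainder}]
Fix $q\ge1$, and take $\varepsilon=\delta/q$ and $K=q(2q+2)$. By Proposition~\ref{poly} and Taylor's formula for $\cE$ and $\cS$, there is a polynomial $p_N$ of bounded degree such that
\[
\epsilon_N:=R_N'-p_N=O(N^{-K})\quad\text{on }[-N^{-\varepsilon},N^{-\varepsilon}].
\]
By Lemma~\ref{mean}, $p_N=O(N^{1-2\delta})$ on this interval. Markov's inequality for polynomials then gives $p_N^{(j)}=O(N^{1-\delta})$ there, for all $j\le q$.

We treat $\epsilon_N$ by finite differences, as in \cite[Section~4.4]{BLS}. The $s$-derivatives of $N\cL(U_s)$ are $O(N^2)$, so $\epsilon_N^{(q)}=O(N^{2q+2})$. With the step $h=N^{-2q-2}$,
\[
|\epsilon_N^{(q-1)}(0)|\le Ch^{1-q}\|\epsilon_N\|_\infty+Ch\|\epsilon_N^{(q)}\|_\infty=O(1).
\]
Hence $R_N^{(q)}(0)=p_N^{(q-1)}(0)+O(1)=O(N^{1-\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the family given by Lemma~\ref{family} with $K=q+1$. Since $|\cL(f)|\le CN$, confining the particles to $\Omega$ changes the cumulant by an exponentially small amount. The derivative $\partial_s^q\log Z_N(0)$ depends only on the $q$-jet of $U_s$ at $s=0$. Therefore
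\[
\langle\cL(f)^q\rangle_c=(-N)^{-q}\,\partial_s^q\log Z_N(0)+O(e^{-cN}).
\]
Theorem~\ref{remainder} and \eqref{coeffs} now give \eqref{expansion}.
\end{proof}

\section{Conclusion}

For $0<\beta\le2$ and a regular simply connected droplet in the plane, every cumulant of a smooth linear statistic is obtained, to two orders, by differentiating the energy and the entropy of the equilibrium measure. This justifies, in that setting, the exchange of limits on which the formulas of \cite{WZ,DLMS,BLS} rely.

The prediction of \cite{BLS} also covers $\beta>2$ and dimensions $d\ge3$, and we have not proved it in those cases. In the plane, the only obstacle is Lemma~\ref{agmon}: the rest of our argument applies at any $\beta$ for which that lemma holds. For $\beta>2$, the coefficients $c_{ij}$ in \eqref{bochner} change sign, and a new idea is needed. Droplets with holes are not covered either, since a quasiconformal deformation of the bulk cannot map them to a disk.

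\end{document}
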